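\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ram}{ram}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Negative curvature on hyperplane complements]{Negatively curved Hermitian metrics on the complement of $2n+1$ hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cowen constructed negatively curved metrics on the complement of $2^n+1$ hyperplanes in general position in $\PP^n$. We lower the number of hyperplanes to the optimal value: the complement of any $2n+1$ hyperplanes in general position carries a complete Hermitian metric of holomorphic sectional curvature at most $-1$. The construction rests on an inequality for third moments, which allows us to bend the flat metric of an algebraic torus. It applies equally to $2m+1$ numerically proportional ample divisors on a projective manifold, with arbitrary singularities, provided that at most $m$ of them pass through any point. As an application, we obtain a degree bound for algebraic curves which includes a ramification term. An example shows that proportionality cannot be dropped.
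\end{abstract}

\maketitle

\section{Introduction}

Complements of hyperplanes are among the oldest examples of hyperbolic manifolds of higher dimension. Their study goes back to Borel, Bloch, and Cartan, whose work led to the following generalization of the theorems of Picard and Landau (see also Green \cite{Green}).

\begin{theorem}[Dufresnoy \cite{Duf}]\label{duf}
The complement of $2n+1$ hyperplanes in general position in $\PP^n$ is complete hyperbolic and hyperbolically embedded in $\PP^n$.
\end{theorem}

For $n=1$ this is explained by curvature: the thrice-punctured sphere has a complete metric of curvature at most $-1$, and Ahlfors' Schwarz lemma \cite{Ahl} does the rest. It is an old problem to find such a metric in higher dimensions. In 1974, Cowen \cite{Cowen} constructed negatively curved metrics on the complement of $2^n+1$ hyperplanes. This is the right number only for $n\leq 2$, and Cherry and Eremenko \cite[Section 1]{CE} remark that it seems difficult to carry the method down to $2n+1$. We solve the problem in all dimensions.

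\begin{theorem}\label{main}
Let $H_1,\ldots,H_q$ be hyperplanes in general position in $\PP^n$, with $q\geq 2n+1$. Then $\PP^n\setminus\bigcup_j H_j$ carries a complete Hermitian metric whose holomorphic sectional curvature is at most $-1$ and which dominates a positive multiple of the Fubini--Study metric.
\end{theorem}

No genericity beyond general position is required. A classical example shows that the number of hyperplanes is optimal.

\begin{example}
Let $H_1,\ldots,H_{2n}$ be in general position. The line joining the points $H_1\cap\cdots\cap H_n$ and $H_{n+1}\cap\cdots\cap H_{2n}$ meets the hyperplanes in these two points only. The complement therefore contains a copy of $\CC^*$. By the Schwarz lemma, it has no Hermitian metric of holomorphic sectional curvature at most $-1$.
\end{example}

Eremenko and Sodin \cite{ES} (see also \cite{Er}) discovered that Picard's theorem for $2n+1$ hyperplanes does not depend on their linearity, and extended it to hypersurfaces. The same is true of Theorem \ref{main}. For an effective divisor $D_j$ with canonical section $s_j$, we write $\lambda_j=-\log\|s_j\|^2$, where the norm comes from a smooth Hermitian metric on $\mathcal{O}(D_j)$ scaled so that $\lambda_j\geq 0$.

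\begin{theorem}\label{divisors}
Let $X$ be a smooth complex projective variety with a Hermitian metric $\omega$. Let $D_1,\ldots,D_q$ be effective ample divisors on $X$ with proportional numerical classes, and let $D=\sum_j D_j$. Suppose that at most $m$ of the $D_j$ pass through any point and that $q\geq 2m+1$. Then $X\setminus D$ carries a complete Hermitian metric $g$ of holomorphic sectional curvature at most $-1$ such that, for some $c>0$,
\begin{equation}\label{poincare}
g\geq c\left(\omega+\sum_{j=1}^q\frac{|\partial\lambda_j|^2}{(1+\lambda_j)^2}\right).
\end{equation}
\end{theorem}

The divisors may be singular and may have common components. In particular, the theorem covers any $2n+1$ hypersurfaces in general position in $\PP^n$. We deduce it from a statement which, in the spirit of \cite{ES}, involves only potentials.

\begin{theorem}\label{potentials}
Let $(Y,\omega)$ be a K\"ahler manifold whose holomorphic sectional curvature is bounded above. Let $\lambda_1,\ldots,\lambda_q:Y\to[0,\infty)$ be smooth functions, each with Levi form $\omega$. Suppose that there are a constant $G>0$ and an integer $m$ with $0\leq m<q/2$ such that, at each point of $Y$, at most $m$ of the $\lambda_j$ exceed $G$. Then $Y$ carries a Hermitian metric $g$ of holomorphic sectional curvature at most $-1$ such that, for some $c>0$,
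\begin{equation}\label{lower}
g\geq c\left(\omega+\sum_{i<j}\frac{|\partial\lambda_i-\partial\lambda_j|^2}{(1+\lambda_i+\lambda_j)^2}\right).
\end{equation}
\end{theorem}

As Demailly \cite{Dem} observed, a negatively curved metric gives more information than hyperbolicity, because it also restricts the singularities of curves. For a nonconstant morphism $f:C\to X$ from a smooth projective curve with $f(C)\not\subset D$, let $\ram(f)$ be the number of zeros of $df$ on $C\setminus f^{-1}(D)$, counted with multiplicity.

\begin{corollary}\label{curves}
In the situation of Theorem \ref{divisors}, there is a constant $c>0$ such that every such morphism $f$, from a curve of any genus $\gamma$, satisfies
\[
c\deg f^*D\leq 2\gamma-2+\#f^{-1}(D)-\ram(f).
\]
\end{corollary}

The ramification term shows that the hypothesis on numerical classes is needed. In Example \ref{cusp} we give five ample curves on $\PP^1\times\PP^1$, no three of which meet, whose complement has no Hermitian metric of holomorphic sectional curvature at most $-1$.

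There are three steps in the proof of Theorem \ref{potentials}. The differences of the $\lambda_j$ are pluriharmonic, so they define a flat structure, and their values stay close to a polyhedral cone. The first step is to observe that a cubic form is positive on this cone when $q>2m$ (Lemma \ref{skew}). The second is to polarize the cubic form, which yields a negatively curved perturbation of the flat metric with sublinear growth (Lemma \ref{bend}). Because of this slow growth, the perturbation can be joined to a metric of cusp type at the price of an arbitrarily small error in the curvature. The third step absorbs the error by induction on $m$.

Section \ref{prelim} collects the rules for computing with holomorphic sectional curvature, and Section \ref{proofsec} contains the proof of Theorem \ref{potentials}. Section \ref{relations} compares the construction with earlier methods. Theorems \ref{main} and \ref{divisors} are deduced in Section \ref{divsec}, and algebraic curves are treated in Section \ref{curvesec}.

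\section{Definitions and preliminaries}\label{prelim}

We fix our notation and recall how curvature behaves under sums, pullbacks, and conformal changes. The use of sums goes back to Grauert and Reckziegel \cite{GR} and Wu \cite{Wu}. We include proofs because we must allow degenerate forms.

\subsection{Pseudometrics}
Let $Y$ be a complex manifold with holomorphic tangent bundle $TY$. We identify a Hermitian form $g$ with the function $g(v)=\sum g_{a\bar b}v^a\bar v^b$ on $TY$. Products of forms, and inequalities between them, refer to these functions. A \emph{pseudometric} is a smooth positive semidefinite Hermitian form, and a \emph{metric} is a positive definite one. The Levi form of a smooth real function $\psi$ is
\[
\LL\psi(v)=\sum_{a,b}\frac{\partial^2\psi}{\partial z^a\partial\bar z^b}v^a\bar v^b.
\]

\subsection{Holomorphic sectional curvature}

\begin{definition}
For a pseudometric $g$ and $v\in TY$, we set
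\[
Q_g(v)=\inf_f\ \frac{\partial^2}{\partial z\,\partial\bar z}\,g(f'(z))\Big|_{z=0}\in[-\infty,\infty),
\]
where $f$ runs over the germs at $0\in\CC$ of holomorphic curves in $Y$ with $f'(0)=v$.
\end{definition}

In local coordinates, with $w=f''(0)$ and with derivatives acting on the coefficients of $g$, this reads
\begin{equation}\label{Qformula}
Q_g(v)=\inf_w\Big\{(\partial_v\partial_{\bar v}g)(v,\bar v)+2\re\,(\partial_{\bar v}g)(w,\bar v)+g(w,\bar w)\Big\}.
\end{equation}
If $g$ is a metric, completing the square gives $Q_g(v)=-R(v,\bar v,v,\bar v)$, where $R$ is the Chern curvature tensor. The holomorphic sectional curvature of $g$ is thus $-Q_g/g^2$, and it is at most $-1$ exactly when $Q_g\geq g^2$. Note that $Q_{cg}=cQ_g$ for constants $c>0$. Hence, if $Q_g\geq cg^2$, then $cg$ has holomorphic sectional curvature at most $-1$.

\begin{lemma}\label{rules}
Let $g$ and $h$ be pseudometrics on $Y$.
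\begin{enumerate}
\item[(a)] We have $Q_{g+h}\geq Q_g+Q_h$.
\item[(b)] If $F:Z\to Y$ is holomorphic, then $Q_{F^*g}(v)\geq Q_g(dF(v))$.
\item[(c)] For a smooth real function $\psi$, we have $Q_{e^\psi g}=e^\psi(Q_g+g\,\LL\psi)$.
\item[(d)] Let $g'$ be a metric on an open set $Y'\subset Y$ with $Q_{g'}\geq g'^2$, and let $\varphi\geq 0$ be a smooth function on $Y$ with support in $Y'$. Then $\varphi^4g'$, extended by zero, is a pseudometric on $Y$, and
\[
Q_{\varphi^4g'}\geq \tfrac12\varphi^4g'^2-8\big(\varphi|\LL\varphi|+|\partial\varphi|^2\big)^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) are immediate from the definition. For (c), let $f'(0)=v$, $p(z)=g(f'(z))$, and $b=\partial\psi(v)$. At $z=0$,
\[
(e^{\psi\circ f}p)_{z\bar z}=e^\psi\big(p_{z\bar z}+2\re(bp_{\bar z})+|b|^2p+g(v)\LL\psi(v)\big).
\]
The first three terms in parentheses add up to $g(\tilde f')_{z\bar z}(0)$, where $\tilde f(z)=f(z+bz^2/2)$. Since $f\mapsto\tilde f$ permutes the germs with derivative $v$, (c) follows.

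In (d), we have $Q_{\varphi^4g'}\geq0$ at the zeros of $\varphi$, because a nonnegative function has nonnegative Laplacian where it vanishes. Where $\varphi>0$, part (c) gives
\[
Q_{\varphi^4g'}\geq\varphi^4g'^2+4\varphi^2g'\big(\varphi\LL\varphi-|\partial\varphi|^2\big),
\]
and we conclude with the inequality $4ab\leq\frac12a^2+8b^2$.
\end{proof}

\subsection{The Ahlfors--Schwarz lemma}
We will use the lemma of \cite{Ahl} in the following form.

\begin{lemma}\label{schwarz}
Let $g$ be a metric on $Y$ with $Q_g\geq g^2$. Let $f$ be a holomorphic map from a plane domain to $Y$, and let $p=g(f')$. Then $(\log p)_{z\bar z}\geq p$ wherever $p>0$. If the domain is the unit disc, then $p\leq 2(1-|z|^2)^{-2}$. If it is the punctured unit disc, then $p\leq 2|z|^{-2}(\log|z|^2)^{-2}$.
\end{lemma}

\begin{proof}
Where $p>0$, formula \eqref{Qformula} gives $Q_{f^*g}(\partial/\partial z)=p(\log p)_{z\bar z}$. The first assertion therefore follows from Lemma \ref{rules}(b). The others are Ahlfors' comparison with the Poincar\'e metric.
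\end{proof}

\section{Proof of Theorem \ref{potentials}}\label{proofsec}

For the first two lemmas, fix integers $m\geq1$ and $q>2m$. Let
\[
E=\Big\{x\in\RR^q:\sum_jx_j=0\Big\},\qquad E_\CC=E\otimes\CC,
\]
with their standard norms, and put $\rho=(1+|x|^2)^{1/2}$. Let $\Sigma\subset E$ be the closed cone of vectors whose smallest coordinate occurs at least $q-m$ times. The hypothesis $q>2m$ enters the construction through the following inequality.

\begin{lemma}\label{skew}
Every nonzero $x\in\Sigma$ satisfies $\sum_jx_j^3>0$.
\end{lemma}

\begin{remark}
In statistical language, a nonzero nonnegative random variable that vanishes with probability greater than $1/2$ has positive skewness. For $q=2m$ the lemma fails at $x=(1,\ldots,1,-1,\ldots,-1)$.
\end{remark}

\begin{proof}
Let $w_j=x_j-\min_ix_i$ and $\mu_l=\frac1q\sum_jw_j^l$, so that $x_j=w_j-\mu_1$ and $\mu_1>0$. At most $m$ of the $w_j$ are nonzero. The Cauchy--Schwarz inequality gives $\mu_1^2\leq\frac mq\mu_2<\frac12\mu_2$ and $\mu_2^2\leq\mu_1\mu_3$. Therefore
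\[
\frac1q\sum_jx_j^3=\mu_3-3\mu_1\mu_2+2\mu_1^3\geq\frac{(\mu_2-\mu_1^2)(\mu_2-2\mu_1^2)}{\mu_1}>0.\qedhere
\]
\end{proof}

Next we consider smooth families $k(x,\xi)$ of Hermitian forms in $\xi\in E_\CC$, possibly indefinite, parametrized by $x\in E$. We write $\nabla$ for differentiation in $x$, and $\nabla_\xi$ for the derivative in $x$ along the complex vector $\xi$, the second argument of $k$ being held fixed. Put
\[
Lk(x,\xi)=\nabla_\xi\nabla_{\bar\xi}\,k(x,\xi).
\]
This is the first term in \eqref{Qformula} when $k$ is regarded as a form on $E_\CC$, with coordinate $\zeta$ and $x=\zeta+\bar\zeta$.

\begin{lemma}\label{bend}
There are constants $0<\alpha<1$ and $c,C,\eta>0$, and a smooth family $k$ of Hermitian forms, such that
\begin{align}
\|\nabla^ik(x)\|&\leq C\rho^{1-\alpha-i}&&\text{for $x\in E$ and $i=0,1,2$},\label{ksize}\\
Lk(x,\xi)&\geq c\rho^{-1-\alpha}|\xi|^4&&\text{for $\dist(x,\Sigma)\leq\eta$ and $\xi\in E_\CC$}.\label{kgain}
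\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{skew}, there is $a>0$ such that $\sum_jx_j^3\geq2a$ for all unit vectors $x\in\Sigma$. For $y=(s,x)\neq0$ in $\RR\times E$, define
\[
\kappa(y,\xi)=a|y||\xi|^2-\sum_{j=1}^qx_j|\xi_j|^2,\qquad \tilde k(y,\xi)=|y|^{-\alpha}\kappa(y,\xi).
\]
We will take $k(x,\xi)=\tilde k((1,x),\xi)$. Since $\tilde k$ is homogeneous of degree $1-\alpha$ in $y$ and $|(1,x)|=\rho$, the estimate \eqref{ksize} holds for every $\alpha$.

Suppose that $|y|=|\xi|=1$. Put $\sigma=\sum_jx_j\xi_j$ and $\theta=1-|\sigma|^2\geq0$. Then $\nabla_\xi|y|=\sigma$ and $L|y|=\theta$, so
\begin{align*}
\nabla_\xi|y|^{-\alpha}&=-\alpha\sigma,& L|y|^{-\alpha}&=\alpha(\alpha+1)|\sigma|^2-\alpha\theta,\\
\nabla_\xi\kappa&=a\sigma-\sum_j\xi_j|\xi_j|^2,& L\kappa&=a\theta.
\end{align*}
The product rule yields
\begin{equation}\label{expand}
L\tilde k=a\theta+\alpha P+\alpha^2|\sigma|^2\kappa,\qquad P=(|\sigma|^2-\theta)\kappa-2\re(\bar\sigma\nabla_\xi\kappa),
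\end{equation}
where $P$ does not depend on $\alpha$.

Let $\mathcal K$ be the compact set of pairs $(y,\xi)$ with $|y|=|\xi|=1$ and $x\in\Sigma$. At a point of $\mathcal K$ where $\theta=0$, equality holds in the Cauchy--Schwarz inequality, so $|x|=1$ and $\xi=\sigma x$ with $|\sigma|=1$. There we have $\kappa=a-\sum_jx_j^3$ and $\nabla_\xi\kappa=\sigma\kappa$, whence
\[
P=-\kappa\geq a.
\]
It follows that $\theta$ is bounded away from zero on the compact set $\mathcal K\cap\{P\leq0\}$. Hence there are $N\geq1$ and $b>0$ with $Na\theta+P\geq b$ on $\mathcal K$. For $0<\alpha<1/N$, formula \eqref{expand} gives
\[
L\tilde k\geq\alpha b-\alpha^2\max_{\mathcal K}|\kappa|\quad\text{on }\mathcal K.
\]
Fix $\alpha$ so small that the right-hand side is positive. By compactness, there are $c,\eta>0$ such that $L\tilde k\geq c$ whenever $|y|=|\xi|=1$ and $\dist(x,\Sigma)\leq\eta$. Finally, $\dist(x/\rho,\Sigma)\leq\dist(x,\Sigma)$ because $\Sigma$ is a cone and $\rho\geq 1$. Thus \eqref{kgain} follows by homogeneity.
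\end{proof}

We turn to the setting of Theorem \ref{potentials}. Put
\[
\bar\lambda=\frac1q\sum_j\lambda_j,\qquad x_j=\lambda_j-\bar\lambda,\qquad \xi_j=\partial x_j.
\]
Then $x:Y\to E$ is pluriharmonic and $\xi$ is a holomorphic $1$-form with values in $E_\CC$. Locally, $x=F+\bar F$ and $\xi=dF$ for a holomorphic map $F$ into $E_\CC$. We regard functions of $x$, such as $\rho$, as functions on $Y$, and functions of $(x,\xi)$ as functions on $TY$. For a smooth function $\varphi$ of $x$, we have
\begin{equation}\label{chain}
\partial\varphi=\nabla_\xi\varphi,\qquad\LL\varphi=\nabla_\xi\nabla_{\bar\xi}\varphi.
\end{equation}
The following lemma starts the induction.

\begin{lemma}\label{bounded}
The conclusion of Theorem \ref{potentials} holds if all the $\lambda_j$ are bounded.
\end{lemma}

\begin{proof}
Choose $N>0$ with $Q_\omega\geq(1-N)\omega^2$, and let $g=e^{N\lambda_1}\omega+e^{|x|^2}|\xi|^2$. The form $|\xi|^2$ is locally the pullback of a flat metric, so $Q_{|\xi|^2}\geq0$. Also $\LL|x|^2=2|\xi|^2$. By Lemma \ref{rules},
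\[
Q_g\geq e^{N\lambda_1}\omega^2+2e^{|x|^2}|\xi|^4.
\]
As $\lambda_1$ and $x$ are bounded, this is at least $cg^2$ for some $c>0$. The metric $cg$ has the required curvature, and it satisfies \eqref{lower} because $\partial\lambda_i-\partial\lambda_j=\xi_i-\xi_j$.
\end{proof}

Now let $m\geq1$. Multiplying $\omega$ and all the $\lambda_j$ by the same positive constant affects only the constants in the theorem. We may therefore assume that $G\leq\min\{1,\eta/\sqrt q\}$, with $\eta$ as in Lemma \ref{bend}. If we replace by zero those coordinates of $(\lambda_1,\ldots,\lambda_q)$ that are at most $G$ and project orthogonally to $E$, we obtain a point of $\Sigma$. Hence
\begin{equation}\label{near}
\dist(x,\Sigma)\leq\eta\quad\text{on }Y.
\end{equation}
At each point some $\lambda_i$ is at most $1$, and $\bar\lambda=\lambda_i-x_i$. Moreover, $|x|\leq\sum_j\lambda_j$. Consequently,
\begin{equation}\label{compare}
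\bar\lambda\leq2\rho,\qquad\lambda_j\leq3\rho,\qquad\rho\leq1+q\bar\lambda.
\end{equation}
For a parameter $R\geq1$, put
\[
\tau=\frac{|\xi|^2}{\rho^2},\qquad u_R=\frac{\rho R}{\rho+R}.
\]
Note that $\frac12\leq u_R\leq R$.

\begin{lemma}\label{top}
There is a constant $C_*$ with the following property. For every $R\geq1$ there is a pseudometric $h_R$ on $Y$, lying between two positive multiples of $\tau$ (which may depend on $R$), such that
\[
Q_{h_R}\geq u_R\big(\tau^2-C_*R^{-\alpha}\omega^2\big).
\]
\end{lemma}

\begin{proof}
All constants in this proof are positive and independent of $R$. Fix a smooth function $\beta:\RR\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Let $k$ be as in Lemma \ref{bend}, and put
\[
k_R=\beta(\rho/R)\,k,\qquad B=KR^{1-\alpha},\qquad h=B|\xi|^2+k_R,
\]
where $K\geq1$ is a large constant. The family $k_R$ vanishes for $\rho\geq2R$ and satisfies \eqref{ksize} uniformly in $R$. For large $K$ we therefore have
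\begin{equation}\label{hsize}
\tfrac12B|\xi|^2\leq h\leq2B|\xi|^2
\end{equation}
for all $(x,\xi)\in E\times E_\CC$. Thus $h$ is locally the pullback under $F$ of a metric on $E_\CC$. Lemma \ref{rules}(b) and formula \eqref{Qformula} give
\[
Q_h\geq Lk_R-CB^{-1}\|\nabla k_R\|^2|\xi|^4.
\]
For $\rho\leq2R$, the last term is at most
\[
C'K^{-1}R^{\alpha-1}\rho^{-2\alpha}|\xi|^4\leq 2C'K^{-1}\rho^{-1-\alpha}|\xi|^4.
\]
In view of \eqref{kgain} and \eqref{near}, there are constants $c_1,C_1$, independent of $K$, such that for all large $K$,
\begin{equation}\label{Qh}
Q_h\geq\begin{cases}
c_1\rho^{-1-\alpha}|\xi|^4&\text{if }\rho\leq R,\\
-C_1R^{-1-\alpha}|\xi|^4&\text{if }R\leq\rho\leq2R,\\
0&\text{if }\rho\geq2R.
\end{cases}
\end{equation}
We fix such a $K$ with $K\geq450qC_1$.

Next we introduce a conformal factor of the kind used by Carlson and Griffiths \cite{CG}:
\[
t_j=R+\lambda_j+\bar\lambda,\qquad\Psi=R^2\prod_{j=1}^qt_j^{-2/q}.
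\]
By \eqref{compare}, we have $(R+\rho)/q\leq t_j\leq5(R+\rho)$. Also $\LL t_j=2\omega$, and $\sum_j|\partial t_j|^2\geq|\xi|^2$ because $\xi$ is the orthogonal projection of $(\partial t_1,\ldots,\partial t_q)$ to $E_\CC$. Hence
\[
\LL\log\Psi=\frac2q\sum_j\left(\frac{|\partial t_j|^2}{t_j^2}-\frac{2\omega}{t_j}\right)\geq\frac{2|\xi|^2}{25q(R+\rho)^2}-\frac{4q\,\omega}{R+\rho}.
\]
By Lemma \ref{rules}(c) and \eqref{hsize},
\begin{equation}\label{QPsi}
\Psi^{-1}Q_{\Psi h}\geq Q_h+\frac{B|\xi|^4}{25q(R+\rho)^2}-\frac{8qB|\xi|^2\omega}{R+\rho}.
\end{equation}
For $R\leq\rho\leq2R$, the middle term is at least $2C_1R^{-1-\alpha}|\xi|^4$ by the choice of $K$, so half of it cancels the negative contribution in \eqref{Qh}. With $r=\min\{\rho,R\}$, the first two terms on the right of \eqref{QPsi} therefore add up to at least $c_2r^{1-\alpha}\rho^{-2}|\xi|^4$ in all three ranges.

The quotient $R/(R+\rho)$ lies between $r/(2\rho)$ and $r/\rho$. So $\Psi$ lies between two constant multiples of $r^2/\rho^2$, and $B/(R+\rho)\leq KR^{-\alpha}$. We obtain
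\begin{align*}
Q_{\Psi h}&\geq2c_3r^{3-\alpha}\tau^2-C_3R^{-\alpha}r^2\tau\omega\\
&\geq c_3r^{3-\alpha}\tau^2-\frac{C_3^2}{4c_3}R^{-2\alpha}r^{1+\alpha}\omega^2\\
&\geq c_3r\tau^2-\frac{C_3^2}{4c_3}R^{-\alpha}r\omega^2,
\end{align*}
using the arithmetic-geometric mean inequality and then $1\leq r\leq R$. Since $u_R\leq r\leq2u_R$, the pseudometric $h_R=c_3^{-1}\Psi h$ satisfies the stated inequality with $C_*=C_3^2/(2c_3^2)$. It lies between two constant multiples of $Br^2\tau$, and hence between two positive multiples of $\tau$ for each fixed $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{potentials}]
We argue by induction on $m$, allowing $Y$ to be disconnected. The case $m=0$ is Lemma \ref{bounded}. Let $m\geq1$, normalize $G$ as above, and consider the open sets
\[
Y_0=\{\rho<65q\},\qquad Y_i=\{\lambda_i>G\}\quad(1\leq i\leq q).
\]
On $Y_0$ all the $\lambda_j$ are bounded by \eqref{compare}, so Lemma \ref{bounded} applies. For $i\geq1$, at each point of $Y_i$ at most $m-1$ of the $q-1$ functions $\lambda_j$ with $j\neq i$ exceed $G$. As $q-1>2(m-1)$, the induction hypothesis applies to these functions. We thus have metrics $g_i$ on $Y_i$, $0\leq i\leq q$, and a constant $c_0>0$ with
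\[
Q_{g_i}\geq g_i^2,\qquad g_i\geq c_0\omega.
\]
Moreover, $g_i$ satisfies \eqref{lower} with the sum restricted to the pairs not containing $i$.

With $\beta$ as in the preceding proof, define
\[
\chi_0=\beta\Big(\frac{\rho}{32q}\Big),\qquad
\chi_i=\Big(1-\beta\Big(\frac{\rho}{16q}\Big)\Big)\Big(1-\beta\Big(\frac{8qx_i}{\rho}\Big)\Big)\quad(1\leq i\leq q).
\]
The support of $\chi_0$ lies in $Y_0$. For $i\geq1$, on the support of $\chi_i$ we have
\begin{equation}\label{support}
\lambda_i\geq x_i\geq\frac{\rho}{8q}\geq2,
\end{equation}
so this support lies in $Y_i$. At each point, at least one of $\chi_0,\ldots,\chi_q$ equals $1$. Indeed, $\chi_0=1$ if $\rho\leq32q$. Otherwise, $\sum_jx_j=0$ implies that $\max_ix_i\geq|x|/(2q)\geq\rho/(4q)$, and $\chi_i=1$ for an index attaining the maximum. In particular,
\begin{equation}\label{cover}
\sum_{i=0}^q\chi_i^4g_i^2\geq c_0^2\omega^2.
\end{equation}

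For $l=1,2$, the derivatives of order $l$ of $\chi_i$ and of $\log u_R$ with respect to $x$ are $O(\rho^{-l})$, uniformly in $R$. By \eqref{chain}, the functions $\varphi_i=u_R^{1/4}\chi_i$ therefore satisfy $\varphi_i|\LL\varphi_i|+|\partial\varphi_i|^2\leq Cu_R^{1/2}\tau$. Lemma \ref{rules}(d) gives
\[
Q_{u_R\chi_i^4g_i}\geq u_R\big(\tfrac12\chi_i^4g_i^2-C_0\tau^2\big),
\]
with $C_0>0$ independent of $R$.

Set $\epsilon=1/(2(q+1)C_0)$, and then choose $R$ so large that $C_*R^{-\alpha}\leq\epsilon c_0^2/4$. Define
\[
g=h_R+\epsilon u_R\sum_{i=0}^q\chi_i^4g_i.
\]
Combining Lemma \ref{rules}(a), Lemma \ref{top}, and \eqref{cover}, we find
\[
Q_g\geq u_R\left(\frac12\tau^2+\frac\epsilon2\sum_i\chi_i^4g_i^2-C_*R^{-\alpha}\omega^2\right)
\geq\frac14\tau^2+\frac\epsilon8\sum_i\chi_i^4g_i^2.
\]
Now that $R$ is fixed, $g$ is at most a constant times $\tau+\sum_i\chi_i^2g_i$. Hence $Q_g\geq cg^2$ for some $c>0$.

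It remains to check \eqref{lower}, which also shows that $g$ is positive definite. At a given point, choose $i$ with $\chi_i=1$. Then $g\geq\frac\epsilon2g_i$ there, which accounts for $\omega$ and for all pairs not containing $i$. If $i\geq1$, then \eqref{support} bounds the remaining terms:
\[
\frac{|\partial\lambda_i-\partial\lambda_j|^2}{(1+\lambda_i+\lambda_j)^2}\leq2(8q)^2\tau.
\]
This is at most a constant times $h_R\leq g$. The metric $cg$ therefore has all the required properties.
\end{proof}

\section{Results of Cowen and relations to other work on hyperplane complements}\label{relations}

Theorem \ref{duf} has several proofs. Dufresnoy's rests on the work of Bloch and Cartan, and Green's \cite{Green} on Brody's rescaling argument. Cherry and Eremenko \cite{CE} made the theorem effective by potential theory. These arguments bound the derivatives of holomorphic discs, but do not produce a negatively curved metric.

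Cowen's construction \cite{Cowen} does produce one, with $2^n+1$ hyperplanes. Babets also developed a curvature approach in arbitrary dimension, but as explained in \cite[Section 1]{CE}, his estimates involve higher derivatives or associated curves. Higher derivatives likewise enter, through Cartan's Wronskian, in the sharp Second Main Theorem recently proved by Ru and Wang \cite{RW} for divisors in subgeneral position. The metric of Theorem \ref{main} depends on the first derivative alone and is Hermitian in it.

For $q$ hyperplanes, the pseudometric $|\xi|^2$ of Section \ref{proofsec} is the restriction of a flat metric under the natural embedding of the complement in $(\CC^*)^{q-1}$. The related positivity of the logarithmic cotangent bundle was studied by Darondeau and Rousseau \cite{DR}, for large arrangements satisfying a further genericity condition. Without such a condition, the curvature of $|\xi|^2$ can vanish however many hyperplanes are removed.

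\begin{example}
Let $n\geq2$, and identify $\PP^n$ with the projective space of polynomials $P(w)$ of degree at most $n$. For distinct nonzero numbers $b_1,\ldots,b_q$, the hyperplanes $P(b_j)=0$ are in general position. Along the germ $P_z(w)=w^2+2zw+2z^2$ we have
\[
\log P_z(b_j)=2\log b_j+\frac{2z}{b_j}+O(z^3).
\]
Thus $\xi$, evaluated on the tangent vector of the germ, is a nonzero constant up to $O(z^2)$. It follows that $Q_{|\xi|^2}$ vanishes on the tangent vector at $z=0$.
\end{example}

Lemma \ref{bend} avoids this difficulty by changing the ambient metric, so the second fundamental form of the embedding is never used. The resulting metrics are in general not K\"ahler. We do not know whether the metric in Theorem \ref{main} can always be chosen K\"ahler.

\section{Metrics on complements of divisors}\label{divsec}

We now apply Theorem \ref{potentials} to the Weil functions of the divisors.

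\begin{proof}[Proof of Theorem \ref{divisors}]
Up to the value of $c$, the inequality \eqref{poincare} does not depend on the choice of $\omega$ or of the norms, and it is unchanged if the $D_j$ are replaced by positive multiples. We may therefore assume that all the $D_j$ have the same first Chern class in $H^2(X,\RR)$. By ampleness and the $\partial\bar\partial$-lemma, the bundles $\mathcal O(D_j)$ then carry Hermitian metrics with a common positive curvature form. Taking $\omega$ to be the corresponding K\"ahler metric, we have $\LL\lambda_j=\omega$ on $Y=X\setminus D$.

Since $X$ is compact, the curvature of $\omega$ is bounded. For each set $J$ of $m+1$ indices, the continuous function $\max_{j\in J}\|s_j\|$ has a positive minimum on $X$. Hence there is $G>0$ such that at most $m$ of the $\lambda_j$ exceed $G$ at any point. Theorem \ref{potentials} provides a metric $g$ on $Y$ of holomorphic sectional curvature at most $-1$ which satisfies \eqref{lower}.

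At a given point, choose $i$ with $\lambda_i\leq G$. The set $\{\lambda_i\leq G\}$ is a compact subset of $X\setminus D_i$, so $|\partial\lambda_i|^2\leq C\omega$ on it. For every $j$ we obtain
\[
\frac{|\partial\lambda_j|^2}{(1+\lambda_j)^2}\leq2(1+G)^2\frac{|\partial\lambda_i-\partial\lambda_j|^2}{(1+\lambda_i+\lambda_j)^2}+2C\omega,
\]
which proves \eqref{poincare}. By \eqref{poincare}, the proper function $\sum_j\log(1+\lambda_j)$ on $Y$ is Lipschitz with respect to $g$. Therefore $g$ is complete.
\end{proof}

Theorem \ref{main} is the case $X=\PP^n$, $D_j=H_j$, and $m=n$.

\begin{remark}
Suppose that the support of $D$ has normal crossings, as it does in Theorem \ref{main}. Near a point of $D$, the right-hand side of \eqref{poincare} is comparable to the product Poincar\'e metric of a punctured polydisc. By Lemma \ref{schwarz}, $g$ is at most a constant times the square of the Kobayashi--Royden metric of $X\setminus D$, which is in turn at most a constant times that product metric. Thus $g$ has Poincar\'e growth along $D$, and $\sqrt g$ is uniformly equivalent to the Kobayashi--Royden metric.
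\end{remark}

\section{Algebraic curves and non-proportional divisors}\label{curvesec}

The following consequence of the Gauss--Bonnet formula is a logarithmic version of an observation of Demailly \cite{Dem}.

\begin{lemma}\label{gauss}
Let $D$ be an effective divisor on a smooth projective variety $X$, and let $g$ be a metric on $X\setminus D$ with $Q_g\geq g^2$. Let $f:C\to X$ be a nonconstant morphism from a smooth projective curve of genus $\gamma$, with $f(C)\not\subset D$, and let $S=f^{-1}(D)$. Then
\[
0<\frac{i}{2\pi}\int_{C\setminus S}g(f'(z))\,dz\wedge d\bar z\leq2\gamma-2+\#S-\ram(f).
\]
\end{lemma}

\begin{proof}
Let $Z$ be the divisor of zeros of $df$ on $C\setminus S$, and regard $S$ as a reduced divisor. Over $C\setminus S$, the form $f^*g$ defines a smooth Hermitian metric on the line bundle $T_C(Z-S)$. Let $e$ be a local holomorphic frame of this bundle. By Lemma \ref{schwarz}, we have $(\log\|e\|^2)_{z\bar z}\geq g(f')$ outside $S$; at the points of $Z$ this holds by continuity.

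Near a point of $S$ we may take $e=z\,\partial/\partial z$. Then $\|e\|^2=|z|^2g(f')$ is bounded by Lemma \ref{schwarz}, so $\log\|e\|^2$ extends to a subharmonic function. The positive measures $\frac{i}{2\pi}\partial\bar\partial\log\|e\|^2$ glue to a measure on $C$ of total mass
\[
-\deg T_C(Z-S)=2\gamma-2+\#S-\ram(f),
\]
and this measure dominates the integrand on $C\setminus S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
Apply Lemma \ref{gauss} to the metric of Theorem \ref{divisors}, with $\omega$ a K\"ahler metric in the class of $D$. Since $g\geq c\omega$, the integral is at least a fixed positive multiple of $\deg f^*D$.
\end{proof}

Finally, we show that Theorem \ref{divisors} fails for ample divisors whose classes are not proportional, already for $m=2$ and $q=5$.

\begin{example}\label{cusp}
Let $X=\PP^1\times\PP^1$, with affine coordinates $z_1,z_2$, and let
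\[
f:\PP^1\to X,\qquad f(t)=\big((t-2)^2,(t+2)^2\big).
\]
Since $z_2-z_1=8t$, the map $f$ is birational onto a curve $\Gamma$ of bidegree $(2,2)$. Its differential vanishes at $t=\infty$.

Let $a,b\geq3$ and $N=2(a+b)$. The map $P\mapsto P\circ f$ sends polynomials of bidegree at most $(a,b)$ to polynomials $\sum_{l\leq N}c_lt^l$. Its kernel consists of the multiples of the equation of $\Gamma$, so its rank is
\[
(a+1)(b+1)-(a-1)(b-1)=N.
\]
Only the monomial $z_1^az_2^b$ contributes to $c_N$ and $c_{N-1}$. The image is therefore the hyperplane $c_{N-1}=-4(a-b)c_N$, which contains $(t-p)^N$ for $p=2(a-b)/(a+b)$.

The bidegrees $(3,3)$, $(9,3)$, and $(3,9)$ give $p=0$, $1$, and $-1$. In each case, the polynomials $P$ with $P\circ f\in\CC\cdot(t-p)^N$ define a linear system $\mathfrak d_p$ of ample curves. Its general member meets $\Gamma$ only at $f(p)$. As $\mathfrak d_p$ contains $\Gamma+|\mathcal O(a-2,b-2)|$, the point $f(p)$ is its only base point. Choose general members
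\[
D_1,D_2\in\mathfrak d_0,\qquad D_3,D_4\in\mathfrak d_1,\qquad D_5\in\mathfrak d_{-1}.
\]
These five ample curves have no common components, and no three of them meet. By a theorem of Levin \cite{Levin}, the complement of $D=\sum_jD_j$ is complete hyperbolic and hyperbolically embedded in $X$. However, $f^{-1}(D)=\{0,1,-1\}$ and $\ram(f)=1$, so the right-hand side in Lemma \ref{gauss} is zero. Hence $X\setminus D$ has no Hermitian metric of holomorphic sectional curvature at most $-1$.
\end{example}

\end{document}
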